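\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\vac}{\varnothing}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\let\epsilon=\varepsilon

\title{A sharp computational threshold for counting\\ list colourings of line graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the zero-temperature antiferromagnetic Potts model on line graphs with hard local fields. That is, we count the proper edge colourings of a graph of maximum degree $\Delta$ in which each edge chooses from its own list of $q$ colours. For large $q$, we show that approximate counting undergoes a computational transition at $q=\frac43\Delta$. There is an FPRAS when $q\ge(\frac43+\epsilon)\Delta$, for graphs of any size and degree. When $q\le(\frac43-\epsilon)\Delta$, approximation within an exponential factor is NP-hard, even on bipartite graphs. Earlier algorithms for general graphs needed about $2\Delta$ colours, below which Glauber dynamics is not ergodic.
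\end{abstract}

\section{Introduction}

In the antiferromagnetic Potts model, every site of a graph carries a spin, and neighbouring sites pay an energy penalty for agreeing. At zero temperature agreement is forbidden, and the configurations are proper colourings. When the graph is a line graph, they are proper edge colourings of the underlying graph. Local fields of infinite strength confine each site to a list of spins.

Let $G=(V,E)$ be a simple graph on $n$ vertices. A \emph{$q$-list assignment} $\LL=(L_e:e\in E)$ gives each edge a set $L_e$ of exactly $q$ colours. The partition function is
\[
Z(G,\LL)=\Big|\Big\{\sigma\in\prod_{e\in E}L_e:\ \sigma_e\ne\sigma_f\text{ whenever $e\neq f$ share a vertex}\Big\}\Big|.
\]
We ask when $Z(G,\LL)$ admits a fully polynomial randomised approximation scheme (FPRAS). This is an algorithm that returns an estimate with relative error at most $\zeta$, with probability at least $\frac34$, in time polynomial in $n$, $q$ and $1/\zeta$. Throughout, $\Delta$ bounds the degrees of $G$, not those of its line graph.

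For two spins, line graphs are remarkably benign. Dyer, Heinrich, Jerrum and M\"uller~\cite{DHJM} showed that the antiferromagnetic Ising model on line graphs can be approximated at every positive temperature, even with local fields. Deterministic algorithms~\cite{BCR} and optimal mixing bounds~\cite{CLV} followed for bounded degree, and Jerrum~\cite{Jerrum} showed that tractability is lost in slightly larger graph classes. The guiding principle in~\cite{DHJM} is to look where ground states are easy to find. For many spins, this principle points to $q\approx\Delta$. List edge colourings exist for $q\ge\Delta$ in bipartite graphs, by Galvin's theorem~\cite{Galvin}, and for $q\ge(1+o(1))\Delta$ in all graphs, by Kahn's~\cite{Kahn}.

Counting algorithms have remained a factor of two away. Abdolazimi, Liu and Oveis Gharan~\cite{ALO} proved rapid mixing of Glauber dynamics for $q\ge(\frac{10}3+\epsilon)\Delta$. Wang, Zhang and Zhang~\cite{WZZ} reached $(2+o(1))\Delta$. Both results allow lists. Recently Haqi~\cite{Haqi} reached $2\Delta+3$ for edge colourings. Glauber dynamics can go essentially no further, since it is reducible in general below $2\Delta$ (see~\cite[\S1]{WZZ}). Whether the region below $2\Delta$ holds algorithms or hardness was asked in~\cite{ALO} and again in~\cite{DKLP}. For list colourings it holds both, and we locate the boundary.

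\begin{theorem}\label{thm:fpras}
For every $\epsilon>0$ there is a $q_0$ with the following property. There is an FPRAS for $Z(G,\LL)$ on all instances in which $\LL$ is a $q$-list assignment, $q\ge q_0$, and $G$ is a simple graph of maximum degree at most $q/(\frac43+\epsilon)$.
\end{theorem}

\begin{theorem}\label{thm:hard}
Fix integers $q\ge4$ and $\Delta\ge\frac34q+4$. There is a $c>1$ such that it is NP-hard to approximate $Z(G,\LL)$ within a factor $c^n$, for bipartite graphs $G$ of maximum degree at most $\Delta$ with $q$-list assignments $\LL$.
\end{theorem}

In Theorem~\ref{thm:fpras}, $q$ may be constant or may grow with $n$, and nothing is assumed about girth. The threshold $\frac43\Delta$ lies strictly between the threshold for existence and the threshold for ergodicity. In particular, the theorems of Galvin and Kahn have no counting analogue unless $\mathrm{RP}=\mathrm{NP}$. When $q$ is not too small we can also sample.

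\begin{theorem}\label{thm:sample}
In the setting of Theorem~\ref{thm:fpras}, suppose also that $q\ge(5\ln 2n)^{100}$. Then one can sample from a distribution within variation distance $\zeta$ of the uniform distribution on proper $\LL$-colourings, in time polynomial in $n$, $q$ and $\log\zeta^{-1}$.
\end{theorem}

We note what is not proved. The constant $q_0$ is very large. We have no sampler for smaller $q$; the usual reduction from sampling to counting is unavailable, because pinning edges destroys the hypothesis. We treat only zero temperature. Finally, Theorem~\ref{thm:fpras} includes ordinary edge colourings, where all lists coincide, but Theorem~\ref{thm:hard} relies on the lists being different.

\section{Overview of the approach}

The constant $\frac43$ has the same source in both theorems. Suppose that $k_u$ colours are \emph{scarce} at a vertex $u$, meaning that they are almost always in use there. A calculation shows that scarcity at the neighbours of $u$ is passed on to $u$, amplified by a factor of at most about $(\Delta-k_u)/(q-\Delta)$. An edge $uv$ can transmit scarcity only if its whole list is scarce at one end or the other, so $k_u+k_v\ge q$. The amplification over two steps is greatest when $k_u=k_v=q/2$, and it then exceeds $1$ exactly when $q<\frac43\Delta$. Below this threshold, a tree of constant size can virtually delete colours from lists, and hardness follows (Section~\ref{sec:neg}). Above it, scarcity dies out.

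The algorithm must still cope with frozen colourings. As in~\cite{JSV,DHJM}, we enlarge the state space by allowing defects, here uncoloured edges called \emph{holes}. Holes are cheap where the colouring is nearly frozen, and expensive elsewhere (Section~\ref{sec:model}). The analysis has three steps.

First, a single-edge dynamics for this model has a large spectral gap, which survives small perturbations of the weights (Section~\ref{sec:gap}). We use the discrete Bochner identity of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP}, recently applied to colourings by Chen and Liu~\cite{CL} and Haqi~\cite{Haqi}. The grouping of same-colour terms into squares at the vertices is as in~\cite{Haqi}. We also retain the second-order term of the identity, and use it to overcome negative curvature at nearly frozen edges. This is in the spirit of variable curvature criteria for diffusions~\cite{CFG}.

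Second, the spectral gap yields approximate mean-field equations. From these we deduce that holes are rare, even under the worst boundary condition at distance $O(\log q)$ (Section~\ref{sec:rare}).

Third, we remove the holes (Section~\ref{sec:pos}). Rejection sampling fails for constant $q$, because a typical configuration may have $\Omega(n)$ holes. Instead we apply inclusion--exclusion and average each term over nearby edges. This turns the constraint ``no holes'' into a perturbation that is \emph{uniformly} small, so the first step applies to it. The ingredients are familiar from other settings: averaging over blocks before a cluster expansion~\cite{OP}, well-separated witness sets~\cite{Alon}, and truncation of the expansion~\cite{HPR}.

\section{Colourings with holes}\label{sec:model}

In Sections~\ref{sec:model}--\ref{sec:pos} we fix $\epsilon>0$ and put $\Delta=q/(\frac43+\epsilon)<\frac34q$. Set
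\[
P=q^{0.01},\qquad H=q^{0.98},\qquad \Lambda=q^{0.96}.
\]
A constant $\delta\in(0,\frac1{12}]$, depending only on $\epsilon$, is specified in Section~\ref{sec:rare}. Asymptotic notation refers to $q\to\infty$, and implicit constants depend only on $\epsilon$ and $\delta$. We assume that $q$ is large. Edges are regarded as two-element sets of vertices.

A \emph{configuration} $\sigma$ gives each edge $e=uv$ a value in $L_e\cup\{*_u,*_v\}$, so that adjacent edges never receive the same colour. The value $*_v$ is a hole \emph{owned} by $v$. We write $\sigma^{e\to x}$ for $\sigma$ with the value of $e$ replaced by $x$. In formulas we also allow an edge to be \emph{vacant}, written $\vac$; it then carries neither a colour nor a hole.

Let $h_v$ be the number of holes owned by $v$. Let $m_{v,c}=1$ if colour $c$ is missing at $v$, and $m_{v,c}=0$ otherwise. For $e=uv$ put
\[
a_e=\sum_{c\in L_e}m_{u,c}\,m_{v,c}.
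\]
Fix a nondecreasing, piecewise polynomial $C^2$ function $\theta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $F(h)=Hh/(H+h)$, and define
\[
b_v=\sum_{e\ni v}\Big(1-\theta\Big(\frac{a_e}{\delta q}\Big)\Big),\qquad
\Psi_v=1-\theta\Big(\frac{32\,b_v}{q}\Big),\qquad
U=P\sum_{v\in V}\Psi_v\,F(h_v).
\]
Thus $b_v$ is a smoothed count of the edges at $v$ with few free colours. We have $\Psi_v=1$ if $b_v\le q/32$, and $\Psi_v=0$ if $b_v\ge q/16$. Call $v$ \emph{active} if $b_v\le q/12$.

Changing the value of an edge $e$ changes each $a_g$ by $O(|g\cap e|)$, and hence each $b_v$ by $O(1)$. So if $v$ is inactive, $\Psi_v$ remains $0$ after any bounded number of changes.

Now regard $U$ as a function of real variables $a_g$ and $h_v\ge0$. Since $0\le F\le H$, $0\le F'\le1$ and $|F''|\le2/H$, the chain rule gives
\begin{align}
\frac{\partial U}{\partial a_g}&=O\Big(\frac{PH}{q^2}\Big),&
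\frac{\partial^2U}{\partial a_g\partial a_{g'}}&=O(PH)\Big(\frac{\one[g=g']}{q^3}+\frac{|g\cap g'|}{q^4}\Big),\label{eq:der1}\\
\frac{\partial^2U}{\partial a_g\partial h_v}&=O\Big(\frac P{q^2}\Big)\one[v\in g],&
\frac{\partial^2U}{\partial h_v\partial h_{v'}}&=O\Big(\frac PH\Big)\one[v=v'].\label{eq:der2}
\end{align}

A real function $W$ of configurations is \emph{admissible} if $W=\sum_iW_i$, where $W_i$ depends only on the edges in a set $E_i$, and
\begin{equation}\label{eq:adm}
\sum_{i:\,e\in E_i}|E_i|\,\|W_i\|_\infty\le\frac1q\qquad\text{for every }e\in E.
\end{equation}
In evaluating $W$, a vacant edge is treated as a hole owned by a fixed endpoint. For admissible $W$ and $\beta\in[0,1]$, define the weight
\begin{equation}\label{eq:w}
w(\sigma)=\Lambda^{\sum_vh_v}\exp\big(-\beta(U+W)\big),
\end{equation}
with $w(\sigma)=0$ if two adjacent edges have the same colour. When $W=0$, proper colourings have weight $1$.

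We need conditional versions of this model. Fix $B\subseteq V$. An edge is \emph{free} if it meets $B$ and is not a hole owned by a vertex outside $B$. Two configurations lie in the same \emph{$B$-class} if they have the same free edges and agree on all other edges. For $B=V$ there is just one class. Within a class, a free edge $e$ takes values in $L_e\cup\{*_v:v\in e\cap B\}$.

Let $\nu$ be the distribution proportional to $w$ on a $B$-class. Consider the continuous-time chain in which a free edge $e$ moves to the value $x$ at rate
\[
r_{e,x}(\sigma)=w(\sigma^{e\to x})/w(\sigma^{e\to\vac}).
\]
This rate does not depend on $\sigma_e$, and the chain is reversible with respect to $\nu$. It is irreducible, because a free edge can always become a hole. Put $s_e=\sum_xr_{e,x}$, including the term $x=\sigma_e$. Then $r_{e,x}/s_e$ is the conditional probability that $\sigma_e=x$, given all other edges.

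A colour of $L_e$ is \emph{available} at $e$ if no adjacent edge has it. Let $\alpha_e\in\{a_e,a_e+1\}$ be the number of available colours.

\begin{lemma}\label{lem:moves}
Let $e=uv$ be free, with $v\in B$.
\begin{enumerate}
\item[(a)] We have $r_{e,c}=1+o(1)$ for each available colour $c$, and
\[
r_{e,*_v}=(1+o(1))\Lambda\exp(-\beta P\Psi_vF'(h_v)).
\]
In particular $r_{e,*_v}\le(1+o(1))\Lambda$, with equality if $v$ is inactive.
\item[(b)] A move changes $\alpha_e$ by at most $1$. At most $2\Delta\alpha_e$ moves decrease it, and each of these assigns a colour.
\item[(c)] Suppose $\alpha_e\le\delta q/2$. If $v$ is active, at least $\delta q^2/16$ moves increase $\alpha_e$ by giving another edge at $v$ a colour that is not available at $e$. If $v$ is inactive, at least $q/8$ moves increase $\alpha_e$ by creating a hole $*_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Changing one edge changes $W$ by at most $2/q$. Colouring a vacant edge changes $O(q)$ of the $a_g$ by $O(1)$, and so changes $U$ by $O(PH/q)=o(1)$. Turning it into $*_v$ increases $U$ by $P\Psi_v(F(h_v+1)-F(h_v))$, evaluated at $\sigma^{e\to\vac}$. This differs from the value of $P\Psi_vF'(h_v)$ at $\sigma$ by $O(P/q+P/H)=o(1)$.

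(b) An adjacent edge releases at most one colour and takes at most one. To decrease $\alpha_e$, it must take a colour available at $e$.

(c) In $\sigma^{e\to\vac}$, at least $q-\Delta\ge q/4$ colours of $L_e$ are missing at $u$. At least $q/4-\alpha_e\geq q/8$ of them are present at $v$, on distinct edges $f\ne e$. These edges are free. Moving such an $f$ to $*_v$, or to another colour that is not available at $e$, increases $\alpha_e$. If $v$ is active, at most $q/12$ edges at $v$ have $a_f\le\delta q$. So at least $q/4-\delta q/2-q/12\ge q/8$ of our edges have $a_f>\delta q$. Each of them can move to at least $\delta q/2$ colours that are not available at $e$.
\end{proof}

\section{The spectral gap}\label{sec:gap}

The aim of this section is the following bound.

\begin{theorem}\label{thm:gap}
For every $B$-class, every admissible $W$ and every $\beta\in[0,1]$, the chain has spectral gap at least $\Lambda/8$.
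\end{theorem}

Fix a function $\phi$ on the class. Expectations are under $\nu$, and $e,f$ range over free edges. Write
\[
\nabla_{e,x}\phi=\phi(\sigma^{e\to x})-\phi(\sigma),\qquad
z_{e,x}=r_{e,x}\nabla_{e,x}\phi,\qquad
\Gamma_e=\sum_xr_{e,x}(\nabla_{e,x}\phi)^2.
\]
The generator is $\G\phi=\sum_{e,x}z_{e,x}$, and the Dirichlet form is $\mathcal E(\phi)=\frac12\sum_e\E\Gamma_e$. We shall prove that
\begin{equation}\label{eq:goal}
\E(\G\phi)^2\ge\tfrac18\Lambda\,\mathcal E(\phi).
\end{equation}
Applying this to eigenfunctions gives Theorem~\ref{thm:gap}.

For $e\ne f$, and values $x,y$ with $r_{e,x},r_{f,y}>0$, let $w(x,y)$ be the weight of $\sigma$ with $e$ set to $x$ and $f$ set to $y$. Define
\[
J=J_{ef}(x,y)=\frac{w(x,y)\,w(\vac,\vac)}{w(x,\vac)\,w(\vac,y)}.
\]

\begin{lemma}\label{lem:bochner}
We have $\E(\G\phi)^2=\frac12\sum_e\E[s_e\Gamma_e]+\mathcal H+\E\mathcal R$, where
\[
\mathcal H=\frac14\sum_{e\ne f}\E\sum_{x,y}r_{e,x}r_{f,y}J\,(\nabla_{e,x}\nabla_{f,y}\phi)^2,\qquad
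\mathcal R=\sum_{e\ne f}\sum_{x,y}(1-J)\,z_{e,x}z_{f,y}.
\]
\end{lemma}

\begin{proof}
Condition on all edges but $e$. Then $\sum_xz_{e,x}=s_e(\E\phi-\phi)$ and $\E\Gamma_e=2s_e\Var\phi$. So the diagonal terms of $\E(\G\phi)^2$ are $\frac12\E[s_e\Gamma_e]$.

For $e\ne f$, split $z_{e,x}z_{f,y}$ into parts with coefficients $J$ and $1-J$. With $x'=\sigma_e$ and $y'=\sigma_f$,
\begin{equation}\label{eq:sym}
w(\sigma)\,r_{e,x}r_{f,y}J=\frac{w(x',y')w(x,y')w(x',y)w(x,y)\,w(\vac,\vac)}{w(x',\vac)w(x,\vac)w(\vac,y')w(\vac,y)}.
\end{equation}
This is invariant under exchanging $x$ with $x'$, and under exchanging $y$ with $y'$. Summed over the four corners of the square $\{x,x'\}\times\{y,y'\}$, the products $\nabla_{e}\phi\,\nabla_{f}\phi$ give $(\nabla_{e,x}\nabla_{f,y}\phi)^2$. Hence the parts with coefficient $J$ sum to $\mathcal H$.
\end{proof}

Define
\[
\hat s_e=\max\Big\{\frac{s_e}2,\ \frac{\delta q}{100}\,\one[e\text{ has an active endpoint in }B]\Big\},\qquad Q=\sum_e\hat s_e\Gamma_e.
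\]
By Lemma~\ref{lem:moves}(a), every free edge has $\hat s_e\ge\Lambda/4$.

\begin{lemma}\label{lem:remainder}
If $x=y$ is a colour and $e,f$ are adjacent, then $J=0$. Otherwise $J=1+o(1)$. Moreover $\mathcal R\ge-o(1)\,Q$ at every configuration.
\end{lemma}

\begin{proof}
Outside the case $J=0$, we have $-\log J=\beta D+O(d(e,f))$. Here $D$ is the mixed second difference of $U$, for setting the vacant edges $e,f$ to $x,y$, and $d(e,f)=\sum_{i:\,e,f\in E_i}\|W_i\|_\infty$. By~\eqref{eq:adm}, the symmetric matrix $d$ has row sums at most $1/q$. In each case below we find $D=o(1)$, which gives the claim about $J$.

We repeatedly use the fact that a nonnegative matrix with row sums at most $\rho_1$ and column sums at most $\rho_2$ has operator norm at most $\sqrt{\rho_1\rho_2}$. Put $Y_e=\sum_x|z_{e,x}|$. By Cauchy--Schwarz, $Y_e^2\le s_e\Gamma_e$, so $\|Y\|_2^2\le2Q$. All errors of the form $O(d(e,f))$ therefore contribute $O(Q/q)$ to $\mathcal R$.

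\emph{Two colours, $x=c$ and $y=c'$.} First exclude the case $J=0$. Treat the $m_{v,c}$ as real variables in $[0,1]$. The two colourings lower four distinct variables from $1$ to $0$. So $D$ is an average of $\sum_{u\in e,\,u'\in f}\partial^2U/\partial m_{u,c}\partial m_{u',c'}$, over points at which every $a_g$ and $h_v$ is within $O(1)$ of its value at $\sigma$. By the chain rule,
\[
\frac{\partial^2U}{\partial m_{u,c}\partial m_{u',c'}}
=\one[c=c',\ uu'\in E,\ c\in L_{uu'}]\,\frac{\partial U}{\partial a_{uu'}}
+O\Big(\sum_{g\ni u,\ g'\ni u'}\Big|\frac{\partial^2U}{\partial a_g\partial a_{g'}}\Big|\Big).
\]
By~\eqref{eq:der1}, the last term contributes $O(k(e,f))$ to $D$, where
\[
k(e,f)=PH\sum_{g,g'}|e\cap g|\Big(\frac{\one[g=g']}{q^3}+\frac{|g\cap g'|}{q^4}\Big)|g'\cap f|.
\]
The matrix $k$ is symmetric, with row sums $O(PH/q)=o(1)$.

Let $M^c$ be the symmetric $V\times V$ matrix whose $(u,u')$ entry is $\beta\,\partial U/\partial a_{uu'}$, evaluated at $\sigma$, if $uu'\in E$ and $c\in L_{uu'}$, and is $0$ otherwise. Its entries are $O(PH/q^2)$, so its norm is $o(1)$. By~\eqref{eq:der1} and~\eqref{eq:der2}, the value of $\partial U/\partial a_{uu'}$ at the points above differs from its value at $\sigma$ by $O(PH/q^3+P/q^2)=O(P/q^2)$. Also $(PH/q^2)^2\le P/q^2$. Expanding the exponential, we obtain
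\begin{equation}\label{eq:J}
1-J=\one[c=c']\Big(\sum_{u\in e,\,u'\in f}(I+M^c)_{uu'}+O(k'(e,f))\Big)+O\big(k(e,f)+d(e,f)\big),
\end{equation}
where
\[
k'(e,f)=\frac P{q^2}\,\big|\{(u,u')\in e\times f:uu'\in E\}\big|+\frac{PH}{q^2}\,|e\cap f|.
\]
Equation~\eqref{eq:J} also holds when $J=0$, since then $|e\cap f|=1$. The matrix $k'$ is symmetric, with row sums $O(P)$.

Put $S_{u,c}=\sum_{e\ni u}z_{e,c}$. The main term of~\eqref{eq:J} contributes
\[
\sum_c\Big(\sum_{u,u'}S_{u,c}(I+M^c)_{uu'}S_{u',c}-(2+o(1))\sum_ez_{e,c}^2\Big)\ge-3\sum_{e,c}z_{e,c}^2,
\]
where the subtracted sum removes the terms $e=f$. The term $k'$ contributes $O(P)\sum_{e,c}z_{e,c}^2$. Both losses are $o(Q)$, because $\sum_cz_{e,c}^2\le2\Gamma_e$ and $P=o(\Lambda)$. The term $k$ contributes $o(\|Y\|_2^2)=o(Q)$.

\emph{A hole $x=*_v$ and a colour $y$.} If $v$ is inactive, then $D=0$. For active $v\in B$, put $X_v=\sum_{e\ni v}|z_{e,*_v}|$. Every free edge at $v$ has $\hat s_e\ge\delta q/100$, so
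\[
X_v^2\le\sum_{e\ni v}\frac{r_{e,*_v}}{\hat s_e}\cdot\sum_{e\ni v}\hat s_e\Gamma_e=O(\Lambda)\sum_{e\ni v}\hat s_e\Gamma_e .
\]
Hence $\|X\|_2^2=O(\Lambda Q)$. By~\eqref{eq:der2}, $|D|=O(P)\,\omega(v,f)$, where $\omega(v,f)=q^{-2}\sum_{g\ni v}|g\cap f|$. The matrix $\omega$ has row sums at most $2$ and column sums at most $4/q$. So these terms contribute $O(Pq^{-1/2})\|X\|_2\|Y\|_2=O(P\sqrt{\Lambda/q}\,)Q=o(Q)$.

\emph{Two holes.} Here $D=0$ unless both holes have the same active owner, and in that case $D=O(P/H)$. These terms contribute $O(P/H)\|X\|_2^2=O(P\Lambda/H)Q=o(Q)$.
\end{proof}

The first term in Lemma~\ref{lem:bochner} is too small at edges with few options. The term $\mathcal H$ makes up the deficit, because neighbouring moves quickly create options.

\begin{lemma}\label{lem:hardy}
We have $\frac12\sum_e\E[s_e\Gamma_e]+\mathcal H\ge\frac12\E Q$.
\end{lemma}

\begin{proof}
Let $V_e=\exp(-\alpha_e/(5q))$. For real $A,A'$ and $\lambda>0$,
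\[
(A'-A)^2\ge A^2(1-\lambda)+A'^2(1-1/\lambda).
\]
Apply this with $A=\nabla_{e,x}\phi(\sigma)$, $A'=\nabla_{e,x}\phi(\sigma^{f\to y})$ and $\lambda=V_e(\sigma^{f\to y})/V_e(\sigma)$. By the symmetry of~\eqref{eq:sym}, the two resulting sums are equal. Thus
\[
\mathcal H\ge\frac12\sum_e\E\sum_xr_{e,x}(\nabla_{e,x}\phi)^2\,\kappa_{e,x},\qquad
\kappa_{e,x}=\sum_{f\ne e}\sum_yr_{f,y}J\Big(1-\frac{V_e(\sigma^{f\to y})}{V_e(\sigma)}\Big).
\]
It suffices to show that $s_e+\kappa_{e,x}\ge\hat s_e$.

By Lemma~\ref{lem:moves}(a,b), the negative terms of $\kappa_{e,x}$ total at most $(1+o(1))\,2\Delta\alpha_e/(5q)\le s_e/2$ in absolute value. So $s_e+\kappa_{e,x}\ge s_e/2$.

Now suppose that $e$ has an active endpoint in $B$. If $\alpha_e>\delta q/2$, then $s_e/2\ge\delta q/100$ already. Otherwise, Lemma~\ref{lem:moves}(c) supplies $\delta q^2/16$ moves $(f,y)$ that increase $\alpha_e$. Each has $y\ne x$, because $y$ is a colour not available at $e$, and so $r_{f,y}J=1+o(1)$. Together they add at least $(1-o(1))\delta q/80\ge\delta q/100$ to $\kappa_{e,x}$.
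\end{proof}

Lemmas~\ref{lem:bochner}--\ref{lem:hardy} give $\E(\G\phi)^2\ge\frac14\E Q\ge\frac1{16}\Lambda\sum_e\E\Gamma_e$. This is~\eqref{eq:goal}, so Theorem~\ref{thm:gap} is proved.

\section{Holes are rare}\label{sec:rare}

In this section $\beta=1$ and $W=0$. Since $\Delta/q$ is a constant less than $\frac34$, we can choose $\eta\in(0,\frac1{40}]$, depending only on $\epsilon$, such that
\begin{equation}\label{eq:eta}
\frac{2\Delta-q+4\eta q}{q-\Delta-\eta q}\le2(1-\eta).
\end{equation}
This is the only place where the constant $\frac43$ is essential. Put
\[
C_0=\frac{2\eta^{-3}+2}{\sqrt\eta},\qquad \tau=2\Big(1+\frac{C_0}\eta\Big),\qquad \delta=\frac1{128\tau},\qquad R=\Big\lceil\frac{\ln q}\eta\Big\rceil+2.
\]

\begin{theorem}\label{thm:rare}
Let $B$ be the ball of radius $R$ about a vertex $o$. On every $B$-class, $\nu(h_o>0)\le\ee^{-P/5}$.
\end{theorem}

Fix such a class. An edge is \emph{inner} if both its ends lie in $B$. A vertex is \emph{inner} if it is within distance $R-1$ of $o$. All edges at an inner vertex are inner, and inner edges are free. An event holds \emph{with overwhelming probability} if it fails with probability $O(\exp(-q^{0.07}))$.

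We use the concentration inequality of Aida and Stroock~\cite{AS}; see also~\cite[Theorem~3.3]{Ledoux}. Suppose a finite reversible chain has spectral gap $\gamma$, and $\sum_{e,x}r_{e,x}(\nabla_{e,x}\phi)^2\le A$ at every state. Then
\[
\nu(|\phi-\E\phi|\ge t)\le6\exp(-c\,t\sqrt{\gamma/A})
\]
for an absolute constant $c>0$. For $\phi=a_g$ or $\phi=h_v$ we may take $A=O(q^2)$. So, by Theorem~\ref{thm:gap},
\begin{equation}\label{eq:conc}
\nu(|\phi-\E\phi|\ge q^{0.6})\le6\exp(-\Omega(q^{0.08}))\qquad\text{for }\phi=a_g\text{ and }\phi=h_v.
\end{equation}

\begin{lemma}\label{lem:t}
For every inner edge $e$ there is a positive number $t_e=O(1/\Lambda)$ such that $s_e=(1+o(1))/t_e$ with overwhelming probability.
\end{lemma}

\begin{proof}
By reversibility, the moves that increase $\alpha_e$ have the same expected total rate as those that decrease it. Lemma~\ref{lem:moves} therefore gives
\[
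\Omega(q\Lambda)\cdot\nu(\alpha_e\le\delta q/2)\le2q\,\E\alpha_e .
\]
Whether or not the probability on the left is at least $\frac12$, it follows that $\E a_e=\Omega(\Lambda)$.

By~\eqref{eq:conc}, with overwhelming probability the variables $a_g$ for $g$ meeting $e$, and $h_v$ for $v\in e$, are all within $q^{0.6}$ of their means. Then $a_e=(1+o(1))\E a_e$. Also, for $v\in e$, the exponent $P\Psi_vF'(h_v)$ is within $O(Pq^{0.6}/H)=o(1)$ of a fixed number. Now apply Lemma~\ref{lem:moves}(a).
\end{proof}

Write $p_{v,c}=\E m_{v,c}$ and $\pi_e(c)=\nu(\sigma_e=c)$. For inner $v$, put $T_v=\sum_{e\ni v}t_e$. Note that
\begin{equation}\label{eq:cap}
1-p_{v,c}=\sum_{e\ni v}\pi_e(c),\qquad\sum_c(1-p_{v,c})\le\Delta.
\end{equation}
The next lemma gives the mean-field equations.

\begin{lemma}\label{lem:mf}
The inner edges can be classified as \emph{regular} or \emph{irregular} so that the following hold.
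\begin{enumerate}
\item[(a)] For inner $v$ and every colour $c$, we have $p_{v,c}\ge(1-o(1))/(1+T_v)$.
\item[(b)] For regular $e=uv$, we have $\sum_{c\in L_e}|\pi_e(c)-t_e\,p_{u,c}\,p_{v,c}|=o(1)$.
\item[(c)] For inner $v$, the irregular edges contribute $o(1)$ to $T_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=uv$ be inner and $c\in L_e$. Put $C_e(c)=\Cov(m_{u,c},m_{v,c})$. The probability that $c$ is available at $e$ is $\E[m_{u,c}m_{v,c}]+\pi_e(c)$. We have $\pi_e(c)=\E[r_{e,c}/s_e]$, $r_{e,c}/s_e\le1$ and $t_e=o(1)$. So Lemmas~\ref{lem:moves}(a) and~\ref{lem:t} give
\begin{equation}\label{eq:mf}
\pi_e(c)=(1+o(1))\,t_e\big(p_{u,c}\,p_{v,c}+C_e(c)\big)+O(q^{-10}).
\end{equation}

To bound the covariances, fix $c$ and consider $\phi=\sum_v\xi_vm_{v,c}$ for a real vector $\xi$. Only moves into and out of colour $c$ change $\phi$. By reversibility, $\mathcal E(\phi)$ can be computed from the former alone, so
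\[
\mathcal E(\phi)\le2\sum_{uv\in E}(\xi_u+\xi_v)^2\le4q\|\xi\|_2^2 .
\]
By Theorem~\ref{thm:gap}, the covariance matrix $\Sigma$ of $(m_{v,c})_{v\in V}$ has norm at most $32q/\Lambda=O(q^{0.04})$. For inner $v$ it follows that
\[
\sum_{e\ni v:\ c\in L_e}C_e(c)^2\le(\Sigma^2)_{vv}\le\|\Sigma\|\,\Sigma_{vv}=O(q^{0.04})(1-p_{v,c}).
\]
By Cauchy--Schwarz and~\eqref{eq:cap},
\begin{equation}\label{eq:cov}
\sum_{e\ni v:\ c\in L_e}|C_e(c)|=O(q^{0.52}),\qquad
\sum_{e\ni v}\ \sum_{c\in L_e}|C_e(c)|=O(q^{1.52}).
\end{equation}

Sum~\eqref{eq:mf} over $e\ni v$, using $t_e=O(q^{-0.96})$ and the first bound in~\eqref{eq:cov}. This gives $1-p_{v,c}\le(1+o(1))T_v\,p_{v,c}+o(1)$, which is (a).

Call $e$ regular if $\sum_{c\in L_e}|C_e(c)|\le q^{0.8}$. Then (b) follows from~\eqref{eq:mf} and $\sum_c\pi_e(c)\le1$. By the second bound in~\eqref{eq:cov}, an inner vertex meets $O(q^{0.72})$ irregular edges, which gives (c).
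\end{proof}

\begin{lemma}\label{lem:contract}
We have $T_o\le\tau$.
\end{lemma}

\begin{proof}
For inner $u$, let $I_u=\{c:p_{u,c}\le\eta\}$ be the set of scarce colours, and define
\[
\lambda_u=\frac{\Delta-(1-\eta)|I_u|+\eta q}{q-\Delta-\eta q},\qquad \Phi_u=\frac{1+T_u}{\sqrt{\lambda_u}}.
\]
By~\eqref{eq:cap}, $(1-\eta)|I_u|\le\Delta$. Hence $\eta\le\lambda_u\le4$, and $\Phi_u=O(q/\Lambda)\le q$.

Now let $u$ be within distance $R-2$ of $o$, so that its neighbours are inner. By~\eqref{eq:cap}, every edge $e\ni u$ satisfies
\[
\sum_{c\in L_e\setminus I_u}p_{u,c}\ge q-\Delta-\eta q .
\]
Combining this with Lemma~\ref{lem:mf}(a,b) gives
\begin{align*}
(1-o(1))(q-\Delta-\eta q)\sum_{e=uv\text{ regular}}\frac{t_e}{1+T_v}
&\le\sum_{e\ni u}\ \sum_{c\in L_e\setminus I_u}\pi_e(c)+o(q)\\
&\le\Delta-(1-\eta)|I_u|+o(q).
\end{align*}
So, for large $q$,
\begin{equation}\label{eq:gain}
\sum_{e=uv\text{ regular}}\frac{t_e}{1+T_v}\le\lambda_u.
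\end{equation}

Call a regular edge \emph{heavy} if $t_e\ge2/(\eta^3q)$. Let $e=uv$ be heavy. Lemma~\ref{lem:mf}(b) gives $t_e\sum_{c\in L_e}p_{u,c}p_{v,c}\le1+o(1)$, so at most $\eta q$ colours of $L_e$ lie outside $I_u\cup I_v$. Thus $|I_u|+|I_v|\ge(1-\eta)q$. By~\eqref{eq:eta},
\[
\sqrt{\lambda_u\lambda_v}\le\frac{\lambda_u+\lambda_v}2\le\frac{2\Delta-(1-\eta)^2q+2\eta q}{2(q-\Delta-\eta q)}\le1-\eta .
\]
The edges that are not heavy contribute at most $2\eta^{-3}+1$ to $T_u$. By~\eqref{eq:gain}, the heavy edges $uv$ contribute at most $\lambda_u\max_v\sqrt{\lambda_v}\,\Phi_v$, where the maximum is over their other endpoints. Dividing by $\sqrt{\lambda_u}$ gives
\[
\Phi_u\le C_0+(1-\eta)\max_{v:\,uv\in E}\Phi_v .
\]
Iterating, $\Phi_o\le C_0/\eta+(1-\eta)^{R-1}q\le C_0/\eta+1$. Finally $T_o\le2\Phi_o\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rare}]
By Lemma~\ref{lem:contract}, at most $4\delta\tau q=q/32$ edges at $o$ have $t_e>1/(4\delta q)$. With overwhelming probability, every other edge at $o$ has $s_e\ge(4-o(1))\delta q$, and hence $a_e\ge2\delta q$. In that case $b_o\le q/32$ and $\Psi_o=1$.

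Next, $\E h_o=\sum_{e\ni o}\E[r_{e,*_o}/s_e]\le2\Lambda\tau$. So~\eqref{eq:conc} shows that $h_o\le H$ with overwhelming probability, and then $F'(h_o)\ge\frac14$. When both events hold, $r_{e,*_o}\le2\Lambda\ee^{-P/4}$ for every $e\ni o$. Therefore
\[
\nu(h_o>0)\le\sum_{e\ni o}\E\Big[\frac{r_{e,*_o}}{s_e}\Big]\le3\Lambda\tau\,\ee^{-P/4}+O\big(q\exp(-q^{0.07})\big)\le\ee^{-P/5}.\qedhere
\]
\end{proof}

\section{Positive results for approximate computation}\label{sec:pos}

Write $w_0=\Lambda^{\sum_vh_v}\ee^{-U}$ for the weight~\eqref{eq:w} with $\beta=1$ and $W=0$. For $v\in V$, let $K_v$ be the Markov kernel that resamples a configuration, in proportion to $w_0$, within its class for the ball of radius $R$ about $v$. Each $K_v$ preserves $w_0$.

We first record that the chains of Section~\ref{sec:model} are efficient. The discrete-time chain $I+\G/(4q|E|)$ is lazy, and by Theorem~\ref{thm:gap} its spectral gap is at least $\Lambda/(32q|E|)$. The logarithm of the reciprocal of its smallest stationary probability is polynomial in $n$ and $q$. By the standard spectral bound~\cite[Theorem~12.4]{LP}, it comes within variation distance $\zeta$ of stationarity, from any initial state, in a number of steps polynomial in $n$, $q$ and $\log\zeta^{-1}$. In particular, $K_v$ can be simulated in polynomial time.

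\subsection{Removing the holes}

\begin{theorem}\label{thm:remove}
There is an admissible function $W$, with $|W|\le n$, such that
\[
Z(G,\LL)=\sum_\sigma w_0(\sigma)\,\ee^{-W(\sigma)},
\]
where the sum is over all configurations, with or without holes. Given $\sigma$ and $\zeta\in(0,1)$, one can compute $W(\sigma)$ within additive error $\zeta$, with probability at least $1-\zeta$, in time polynomial in $n$, $q$ and $1/\zeta$.
\end{theorem}

The proof uses the cluster expansion of Koteck\'y and Preiss~\cite{KP}, in the form given in~\cite[Chapter~5, Theorem~5.4]{FV}. Consider a finite set of polymers $\gamma$, with sizes $|\gamma|$, activities $y_\gamma$, and a symmetric, reflexive relation of incompatibility. Let $\Xi$ be the sum of $\prod_\gamma y_\gamma$ over all pairwise compatible families. Suppose that $|y_\gamma|\le\mu_\gamma$, and that
\begin{equation}\label{eq:kp}
\sum_{\gamma'\text{ incompatible with }\gamma}\mu_{\gamma'}\ee^{|\gamma'|}\le|\gamma|\qquad\text{for all }\gamma.
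\end{equation}
Then $\Xi$ is the exponential of the absolutely convergent series
\[
\sum_{k\ge1}\ \sum_{\gamma_1,\dots,\gamma_k}\varphi(\gamma_1,\dots,\gamma_k)\prod_iy_{\gamma_i}.
\]
The coefficient $\varphi$ depends only on the incompatibility graph of the tuple, and vanishes unless that graph is connected. Moreover, the sum of $|\varphi|\prod_i\mu_{\gamma_i}$ over all tuples containing a given polymer $\gamma$ is at most $\mu_\gamma\ee^{|\gamma|}$.

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Put $\rho=2R+4$ and $N=q^{2\rho+1}$. Then $N$ bounds the size of a ball of radius $2\rho$, and $\ln N=O(\log^2q)=o(P)$. A set of vertices is \emph{separated} if its members are pairwise at distance greater than $\rho$. Two vertices are \emph{linked} if they are at distance at most $2\rho$. At most $(\ee N)^k$ sets of size $k$ that are connected under linking contain a given vertex.

\emph{Inclusion--exclusion.} Order the vertices. Let $\chi_v$ be the indicator that $v$ owns a hole, but no earlier vertex within distance $\rho$ of $v$ does. Write $\chi_S=\prod_{v\in S}\chi_v$. Then $\chi_S=0$ unless $S$ is separated. A configuration has no holes exactly when all the $\chi_v$ vanish, so
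\[
Z(G,\LL)=\sum_\sigma w_0(\sigma)\prod_v(1-\chi_v)=\sum_\sigma w_0(\sigma)\sum_{S\text{ separated}}(-1)^{|S|}\chi_S(\sigma).
\]

\emph{Averaging.} The kernel $K_v$ alters only edges meeting the ball of radius $R$ about $v$, and alters $h_u$ only for $u$ in that ball. The law of its update depends only on the edges meeting the ball of radius $R+3$. So, for separated $S$, the kernels $K_v$ with $v\in S$ act independently, given the initial configuration. Their product $K_S$ preserves $w_0$. Hence
\[
Z(G,\LL)=\sum_\sigma w_0(\sigma)\,\Xi_V(\sigma),\qquad\text{where}\quad
\Xi_Y=\sum_{S\subseteq Y\text{ separated}}(-1)^{|S|}K_S\chi_S .
\]

A \emph{polymer} is a nonempty separated set that is connected under linking. Two polymers are compatible if they are at distance greater than $2\rho$. If $u$ and $v$ are not linked, then $K_u$ does not affect $\chi_v$. So $K_S\chi_S$ factorises over the linked components of $S$. Thus $\Xi_Y(\sigma)$ is the partition function of the polymers contained in $Y$, with activities
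\[
y_\gamma(\sigma)=(-1)^{|\gamma|}K_\gamma\chi_\gamma(\sigma).
\]
This activity depends only on the edges meeting a vertex within distance $\rho$ of $\gamma$. Since $\chi_v\le\one[h_v>0]$, Theorem~\ref{thm:rare} and independence give
\[
|y_\gamma(\sigma)|\le\ee^{-P|\gamma|/5}\qquad\text{for \emph{every} configuration }\sigma.
\]

\emph{Expansion.} Take $\mu_\gamma=\ee^{-P|\gamma|/10}$, so that $|y_\gamma|\le\mu_\gamma^2$. For each vertex $v$,
\[
\sum_{\gamma\ni v}\mu_\gamma\ee^{|\gamma|}\le\sum_{k\ge1}\big(\ee^2N\ee^{-P/10}\big)^k\le\frac1N ,
\]
and~\eqref{eq:kp} follows. The activities are real, so $\Xi_Y>0$.

For $X\subseteq V$, let $-W_X$ be the sum of those terms of the series whose polymers have union $X$. Then $W_X=0$ unless $X$ is connected under linking, and $-\ln\Xi_Y=\sum_{X\subseteq Y}W_X$. A tuple with union $X$ has $\prod_i|y_{\gamma_i}|\le\ee^{-P|X|/10}\prod_i\mu_{\gamma_i}$. Therefore
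\begin{equation}\label{eq:decay}
\sum_{X\ni v}\ee^{P|X|/10}\,\|W_X\|_\infty\le1\qquad\text{for every }v\in V.
\end{equation}

Set $W=-\ln\Xi_V=\sum_XW_X$. The identity in the theorem holds, and $|W|\le n$ by~\eqref{eq:decay}. The function $W_X$ depends on a set $E_X$ of at most $qN|X|$ edges. If $e\in E_X$, then $X$ contains one of at most $2N$ vertices near $e$. So the left side of~\eqref{eq:adm} is at most $2qN^2\max_{k\ge1}k\,\ee^{-Pk/10}\le1/q$, and $W$ is admissible.

\emph{Evaluation.} Let $k=\lfloor(10/P)\ln(2n/\zeta)\rfloor$. By~\eqref{eq:decay}, discarding all $X$ with $|X|>k$ costs at most $\zeta/2$. Since $\ee N\le\ee^{P/10}$, there are only $O(n^2/\zeta)$ remaining connected sets $X$. They can be listed in polynomial time by growing them one vertex at a time. For each of them, M\"obius inversion gives
\[
W_X=-\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\ln\Xi_Y .
\]
By~\eqref{eq:decay}, $\Xi_Y\ge\ee^{-k}$ for these $Y$, and $\ee^k\le2n/\zeta$. So it suffices to know polynomially many numbers $K_S\chi_S(\sigma)$, each within an inverse polynomial additive error. Each is the expectation of a $0/1$ variable that we can simulate in polynomial time. Sample averages give the required accuracy and confidence.
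\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:fpras}]
Take $W$ from Theorem~\ref{thm:remove}, and let $Z_\beta$ be the total weight~\eqref{eq:w} of all configurations. Then $Z_1=Z(G,\LL)$.

For each $\beta\in[0,1]$, we can sample from the distribution proportional to~\eqref{eq:w} within any inverse polynomial variation distance. To do so, run the chain with $B=V$ from a configuration in which every edge is a hole. The transition probabilities involve $W$, which we evaluate by Theorem~\ref{thm:remove}. The chain runs for polynomially many steps, so inverse polynomial accuracy at each step suffices.

Let $M=2nq$, so that $|U+W|\le M$. For $0\le j<M$, the ratio $Z_{(j+1)/M}/Z_{j/M}$ is the expectation of $\exp(-(U+W)/M)$ at $\beta=j/M$. This variable lies in $[1/\ee,\ee]$.

It remains to estimate $Z_0$, for which the weight is just $\Lambda^{\sum_v h_v}$. Add the edges of $G$ one at a time, starting from the empty graph, whose total weight is $1$. Adding $e$ multiplies the total weight by the expectation of $a_e+2\Lambda\in[1,3q]$ in the model on the previous subgraph. Theorem~\ref{thm:gap} applies to that subgraph too.

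So $Z(G,\LL)$ is a product of polynomially many expectations of positive variables, each with a polynomially bounded ratio of maximum to minimum. Polynomially many samples estimate each factor within relative error $\zeta/(4(M+|E|))$, with overall probability at least $\frac34$. The product of the estimates is the required approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
The distribution proportional to $w_0$ is a mixture of its restrictions to the classes of any ball. By Theorem~\ref{thm:rare}, it has a hole with probability at most $n\ee^{-P/5}\le\frac12$. Conditioned on having no holes, it is uniform on the proper colourings. So we draw up to $O(\log\zeta^{-1})$ sufficiently accurate samples, and output the first that has no holes.
\end{proof}

\section{Negative results for approximate computation}\label{sec:neg}

We now prove Theorem~\ref{thm:hard}. Fix $q\ge4$, and put
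\[
a=\lceil q/2\rceil,\qquad d=\lceil(q+a)/2\rceil .
\]
Then $a\le d\le\frac34(q+1)<q$, and $d+3\le\Delta$. The first step is a gadget that makes $a$ colours scarce at its root.

\begin{lemma}\label{lem:gadget}
For every $\omega>0$ there is a rooted tree with a $q$-list assignment, and a set $A$ of $a$ colours, with the following properties. Every vertex has at most $d$ children, and the tree has a proper colouring. In a uniformly random proper colouring, each colour of $A$ is missing at the root with probability at most $\omega$.
\end{lemma}

\begin{proof}
We construct trees $\mathcal T_k$ in which every colour of the distinguished set is missing at the root with the same probability $\omega_k>0$. Let $\mathcal T_0$ be a single vertex, so that $\omega_0=1$.

For $\mathcal T_{k+1}$, take disjoint sets $A$ and $A'$ of $a$ and $q-a$ colours. Join a new root to the roots of $d$ copies of $\mathcal T_k$, by edges with list $A\cup A'$. Rename the colours within the copies so that their distinguished sets contain $A'$, and their lists avoid $A$. This is possible because $q-a\le a$. The distinguished set of $\mathcal T_{k+1}$ is $A$.

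After summing over the colourings of the copies, an edge at the root has relative weight $1$ for a colour in $A$, and $\omega_k$ for a colour in $A'$. So the probability $\pi_i$ that exactly $i$ colours of $A$ are missing at the root satisfies
\[
\pi_i\ \propto\ \binom ai\binom{q-a}{d-a+i}\,\omega_k^{\,i}\qquad(0\le i\le\min\{a,q-d\}).
\]
It follows that
\[
(i+1)\,\pi_{i+1}=\frac{(a-i)(q-d-i)}{d-a+i+1}\,\omega_k\,\pi_i\le\frac{a\,(q-d)}{d-a+1}\,\omega_k\,\pi_i .
\]
The expected number of missing colours of $A$ is $a\,\omega_{k+1}$, by symmetry. Summing over $i$ therefore gives
\[
0<\omega_{k+1}\le\frac{q-d}{d-a+1}\,\omega_k .
\]
The fraction is less than $1$, because $q+a\le2d$. Hence $\omega_k\to0$.
\end{proof}

We reduce from the following problem, which Feige~\cite[Proposition~2.1.2]{Feige} showed to be NP-hard for some constant $\gamma>0$. The input is a CNF formula in which every clause contains three distinct variables, and every variable occurs in exactly five clauses. The task is to distinguish satisfiable formulas from those in which every assignment violates at least a fraction $\gamma$ of the clauses.

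\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We first build a bipartite graph $G_0$ of maximum degree $3$, with \emph{short lists} of size two or three.

For each variable, take a cycle $v_0v_1\cdots v_9$ and private colours $c_0,\dots,c_9$, with indices modulo $10$. Give $v_iv_{i+1}$ the short list $\{c_i,c_{i+1}\}$. The cycle has exactly two proper colourings from these lists. Either every edge $v_iv_{i+1}$ receives $c_{i+1}$, which we read as \emph{true}, or every such edge receives $c_i$, which we read as \emph{false}. The cycle leaves $c_{i-1}$ missing at $v_i$ exactly when the variable is true, and $c_{i+1}$ exactly when it is false.

For each clause, take a vertex and two private colours. Assign the five occurrences of each variable to $v_0,v_2,\dots,v_8$, and join each of these vertices $v_i$ to its clause. The short list of this edge consists of the two colours of the clause, together with $c_{i-1}$ for a positive occurrence or $c_{i+1}$ for a negative one. The three edges at a clause can be coloured if and only if one of its literals is true.

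Let $G_0$ have $m$ edges. Then there are $m/15$ variables and $m/9$ clauses. If the formula is satisfiable, $G_0$ has a proper colouring from its short lists.

Suppose instead that every assignment violates at least $\gamma m/9$ clauses. In an arbitrary proper edge colouring of $G_0$, call an edge \emph{stray} if its colour is outside its short list. Read off an assignment from the cycles without stray edges, and set the other variables arbitrarily. A violated clause has a stray edge either at its own vertex or on the cycle of one of its variables. Each stray edge accounts for at most five clauses. So there are at least $\gamma m/45$ stray edges.

Choose $\omega<1$ with $q\,\omega^{\gamma/135}\le\frac18$. Obtain $G$ by attaching, at each vertex $u$ of $G_0$, a copy of the tree from Lemma~\ref{lem:gadget} rooted at $u$. Each copy uses private colours, and we call its distinguished set $A_u$. Pad the short list of each edge $uv$ of $G_0$ to size $q$ with colours from $A_u\cup A_v$. This is possible because $2a\ge q$. The graph $G$ is bipartite, has maximum degree at most $d+3\le\Delta$, and has $n=O(m)$ vertices.

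Let $Z_*$ be the number of colourings of one tree, which is a positive constant. Then $Z(G,\LL)/Z_*^{|V(G_0)|}$ is a sum over the proper colourings of $G_0$ from the padded lists. The term for a colouring is the product, over $u\in V(G_0)$, of the probability that a random colouring of the tree at $u$ avoids the colours used at $u$ in $G_0$.

A colouring without stray edges contributes $1$. A stray edge has an endpoint $u$ for which its colour lies in $A_u$, and the factor at $u$ is then at most $\omega$. As $G_0$ has maximum degree $3$, a colouring with $j$ stray edges contributes at most $\omega^{j/3}$.

So the ratio $Z(G,\LL)/Z_*^{|V(G_0)|}$ is at least $1$ in the satisfiable case, and at most $q^m\omega^{\gamma m/135}\le8^{-m}$ in the other. An approximation within a factor $2^m$ distinguishes the two cases. Since $n=O(m)$, the theorem follows.
\end{proof}

\end{document}
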